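\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CL}{\mathrm{CL}}
\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\cone}{\operatorname{cone}}

\title{Linear-size set system sparsification:\\A short proof via random unions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

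\begin{abstract}
Brakensiek, Guruswami and Putterman [ICALP 2026] proved that a weighted set system of chain length $k$ has a $(1\pm\eps)$ sparsifier with $O(k\log^2(k/\eps)(\log\log(k/\eps))^2/\eps^2)$ atoms. We give a short, elementary proof of the stronger bound $O(k\log(2/\eps)/\eps^2)$. A single linear program removes a constant fraction of the atoms, and we analyze it by rounding its dual solution to random unions of sets. Arbitrary weights are handled by sorting them. Replacing one union bound in the proof by a classical inequality for VC classes improves the size to $O(k/\eps^2)$, which confirms a conjecture of the same authors.
\end{abstract}

\section{Introduction}

A sparsifier is a small reweighted part of an object that answers the same queries as the whole, up to a small error. In this paper the object is a set system $\calS\subseteq 2^{[m]}$ whose atoms $[m]=\{1,\dots,m\}$ carry nonnegative weights. We look for new weights, supported on few atoms, that preserve the weight of each $S\in\calS$ within a factor $1\pm\eps$. When the atoms are the edges of a graph and $\calS$ consists of its cuts, this is the cut sparsification problem of Karger and Bencz\'ur~\cite{Kar93,BK96}.

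For general set systems, the relevant parameter is the \emph{chain length} $\CL(\calS)$ of Bessiere, Carbonnel and Katsirelos~\cite{BCK20}. It is the largest number of sets of $\calS$ that can be listed so that each contains an atom missing from all earlier ones. Brakensiek and Guruswami~\cite{BG25} showed that $O(\CL(\calS)\log^6 m/\eps^2)$ atoms always suffice, and that some weights require $\CL(\calS)$ atoms. Brakensiek, Guruswami and Putterman then found a simpler proof with a better bound.

\begin{theorem}[Theorem~1.2 of \cite{BGP26}]\label{thm:BGP}
Let $\calS\subseteq 2^{[m]}$ have chain length $k$. For all weights $w\in\R_{\ge0}^m$ and all $\eps>0$, there is a $(1\pm\eps)$ sparsifier of size
\[
O\left(\frac{k\cdot\log^2(k/\eps)\cdot(\log\log(k/\eps))^2}{\eps^2}\right).
\]
\end{theorem}

Theirs is the simplest proof we know of, and it has five stages. A random contraction algorithm counts the light sets. A peeling procedure makes that count applicable. A recursion of depth $\log\log m$ samples the atoms in the unweighted case. Two reductions, by duplicating atoms and by grouping them into weight classes, extend the result to arbitrary weights. Finally, an outer iteration removes the dependence on $m$.

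\subsection{Main Result}

We prove Theorem~\ref{thm:BGP}, in a stronger form, by a different and shorter route.

\begin{theorem}[Main Result]\label{thm:main}
Let $\calS\subseteq 2^{[m]}$ have chain length $k$. For all weights $w\in\R_{\ge0}^m$ and all $\eps\in(0,1)$, there is a $(1\pm\eps)$ sparsifier of size
\[
O\left(\frac{k\log(2/\eps)}{\eps^2}\right).
\]
\end{theorem}

This implies Theorem~\ref{thm:BGP}, where as usual the logarithms are read as being at least $1$. (For $\eps\ge1$, the zero weights are a sparsifier.) Apart from linear programming duality, the proof needs only two textbook inequalities, whose few-line proofs are included.

The argument repeats one step. Sort the atoms by weight, and let $\calU$ consist of all unions of prefixes $S\cap[t]$ of sets $S\in\calS$. This family is small. Choose random signs $x\in\{\pm1\}^m$, and maximize $\langle x,y\rangle$ over those $y\in[-1,1]^m$ that are nearly balanced on every set of $\calU$. If few coordinates of the optimum were $\pm1$, the dual solution would yield two distributions on $\calU$ whose marginals predict $x$, and $\calU$ is too small for that. So, up to sign, many coordinates of $y$ equal $-1$, and multiplying each $w_i$ by $1+y_i$ deletes these atoms.

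The factor $\log(2/\eps)$ comes from a union bound over $\calU$. Using the classical bound for families of small VC dimension in its place, we obtain Conjecture~5.1 of \cite{BGP26}.

\begin{theorem}\label{thm:linear}
In the setting of Theorem~\ref{thm:main}, there is a $(1\pm\eps)$ sparsifier of size $O(k/\eps^2)$.
\end{theorem}

This is optimal in the worst case, already for graph cuts~\cite{CKST19}.

\subsubsection{Consequences for Codes and Cuts}

Let $\calS$ consist of the supports of the codewords of an $n$-dimensional linear code. The codewords in a chain form a triangular matrix with nonzero diagonal, so $\CL(\calS)\le n$. Hence linear codes have sparsifiers, in the sense of Khanna, Putterman and Sudan~\cite{KPS24}, of size $O(n/\eps^2)$ over every field. The cuts of an $n$-vertex graph form an $\F_2$-linear code of dimension less than $n$. So we also recover, without spectral methods, the existence of cut sparsifiers with $O(n/\eps^2)$ edges, due to Batson, Spielman and Srivastava~\cite{BSS09}.

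\subsection{Related Work}

\subsubsection{Sparsification of general set systems}

For unweighted systems, \cite{BG25} bounds the sparsifier size in terms of the \emph{non-redundancy}, which is the VC dimension of the union-closure of $\calS$. That proof combines linear programming duality with Gilmer's entropy inequality for random unions~\cite{Gil22}. Lovett, Meka and Wang~\cite{LMW26} simplified it and reduced the dependence on $m$ to nearly $\log m$. Non-redundancy can be much smaller than chain length, so their bound and ours are incomparable. The idea of taking random unions and then appealing to the small size of the union-closure comes from \cite{BG25}. Our use of it needs no entropy inequality, only the calculation behind randomized rounding for set cover.

\subsubsection{Sparsification by partial coloring}

Reis and Rothvoss~\cite{RR20} built sparsifiers by repeatedly finding a fractional partial coloring $y$ and multiplying the weights by $1+y$. We use this outer loop. They recently obtained linear-size $\ell_1$ sparsifiers in the same way~\cite{RR26}, finding $y$ through volume estimates and a symmetrization theorem for convex bodies. Linear-size sparsifiers have since been found for abelian Cayley graphs, and hence binary linear codes~\cite{BKMT26}, and for sums of seminorms~\cite{BBC26}. To our knowledge, no such bound was known for arbitrary set systems.

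Finding a partial coloring by maximizing a random linear function is an idea of Eldan and Singh~\cite{ES14}, whose analysis assumes that the feasible region has large Gaussian measure. Our contribution is a direct analysis of this program for union-closed families (Lemma~\ref{lem:coloring}), together with the observation that prefixes reduce arbitrary weights to that setting (Lemma~\ref{lem:count}).

\subsubsection{Connections to learning theory}

The count in Lemma~\ref{lem:count} is a case of the Sauer--Shelah bound. We prove it directly, by the minimal spanning set argument familiar from the study of intersection-closed concept classes~\cite{HSW90}. Truncating a function and then applying the Ledoux--Talagrand inequality, as we do in Lemma~\ref{lem:coloring}, is the standard way to prove margin bounds for classifiers.

\subsection*{Organization}

Section~\ref{sec:prelim} contains the definitions and standard tools. Section~\ref{sec:count} counts unions of prefixes. Section~\ref{sec:sparsifiers} proves the partial coloring lemma and deduces Theorems~\ref{thm:main} and~\ref{thm:linear}. Section~\ref{sec:conclusion} lists open questions.

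\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and Definitions}

For $v\in\R^m$ and $S\subseteq[m]$, write $v(S)=\sum_{i\in S}v_i$. We identify a set $U$ with its indicator vector $\one_U$. Thus $\conv(\calU)$ and $\cone(\calU)$ denote the convex combinations and the nonnegative combinations of the indicator vectors of a family $\calU$. Exponentials of vectors are taken coordinatewise.

\begin{definition}
A \emph{$(1\pm\eps)$ sparsifier} of the weights $w\in\R^m_{\ge0}$ for $\calS\subseteq2^{[m]}$ is a vector $\widetilde w\in\R_{\ge0}^m$ such that $|\widetilde w(S)-w(S)|\le\eps\,w(S)$ for all $S\in\calS$. Its \emph{size} is its number of nonzero entries.
\end{definition}

\begin{definition}
A \emph{chain} of length $\ell$ consists of sets $S_1,\dots,S_\ell\in\calS$ and atoms $a_1,\dots,a_\ell$ such that $a_i\in S_i$ for all $i$, and $a_j\notin S_i$ whenever $i<j$. The \emph{chain length} $\CL(\calS)$ is the maximum length of a chain.
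\end{definition}

Relabeling or deleting atoms cannot increase the chain length. If $\CL(\calS)=0$, then all sets are empty and there is nothing to prove.

\subsection{Standard Tools}

We use linear programming duality in the following form. If $y$ maximizes $\langle x,y\rangle$ subject to finitely many constraints $\langle u_j,y\rangle\le b_j$, then $x$ is a nonnegative combination of the vectors $u_j$ whose constraints are tight at $y$.

The \emph{Rademacher average} of a nonempty bounded set $T\subseteq\R^m$ is
\[
\Rad(T)=\E_x\,\sup_{t\in T}\,\langle x,t\rangle,
\]
where $x$ is uniform in $\{\pm1\}^m$. The next two claims are standard (see \cite[Lemmas~26.8 and~26.9]{SB14}), and are proved in Appendix~\ref{appendix}.

\begin{claim}[Union bound]\label{clm:union}
Every nonempty family $\calU\subseteq2^{[m]}$ satisfies $\Rad(\calU)\le\sqrt{2m\ln|\calU|}$.
\end{claim}

\begin{claim}[Ledoux--Talagrand \cite{LT91}]\label{clm:lipschitz}
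If $\psi:\R\to\R$ is $1$-Lipschitz, then
\[
\E_x\,\sup_{t\in T}\,\sum_{i=1}^m x_i\psi(t_i)\le\Rad(T).
\]
\end{claim}

\section{A Counting Bound via Prefixes}\label{sec:count}

A \emph{prefix} of $\calS$ is a set $S\cap[t]$ with $S\in\calS$ and $t\in[m]$. The goal of this section is the following lemma.

\begin{lemma}\label{lem:count}
Suppose that $\CL(\calS)\le k$, where $1\le k\le m$. Let $\calU$ be the family of all unions of prefixes of $\calS$, including the empty union. Then $|\calU|\le(em/k)^k$.
\end{lemma}

The next claim is the only place where chain length is used.

\begin{claim}\label{clm:isolate}
Let $A\subseteq[m]$. If for each $a\in A$ some prefix $P$ satisfies $P\cap A=\{a\}$, then $|A|\le\CL(\calS)$.
\end{claim}

\begin{proof}
List $A$ as $a_1>\dots>a_\ell$, and let $S_i\cap[t_i]$ be the prefix for $a_i$. Then $a_i\in S_i$. For $j>i$ we have $a_j<a_i\le t_i$, and $a_j$ is not in this prefix, so $a_j\notin S_i$. This is a chain of length $\ell$.
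\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
Let $U_A$ be the union of all prefixes disjoint from $A$. Each $U\in\calU$ equals $U_A$ for $A=[m]\setminus U$. Now take an inclusion-minimal $A$ with $U_A=U$. For each $a\in A$ we have $U_{A\setminus\{a\}}\ne U_A$, so some prefix meets $A$ in exactly $\{a\}$. By Claim~\ref{clm:isolate}, $|A|\le k$. Hence $|\calU|\le\sum_{j\le k}\binom mj\le(em/k)^k$.
\end{proof}

\section{Using Random Unions to Build Sparsifiers}\label{sec:sparsifiers}

\subsection{Partial Colorings of Union-Closed Families}

\begin{lemma}\label{lem:coloring}
Let $\calU\subseteq2^{[m]}$ contain $\emptyset$ and be closed under unions. Let $\delta>0$ satisfy $\delta\ge12\Rad(\calU)/m$. Then there is a vector $y\in[-1,1]^m$, with at least $m/20$ coordinates equal to $-1$, such that
\[
|y(U)|\le\delta|U|\qquad\text{for all }U\in\calU.
\]
\end{lemma}

Closure under unions enters through one observation.

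\begin{claim}\label{clm:round}
If $f\in\cone(\calU)$, then $\one-e^{-f}\in\conv(\calU)$.
\end{claim}

\begin{proof}
Write $f=\sum_U\lambda_U\one_U$ with $\lambda_U\ge0$. Select each $U$ independently with probability $1-e^{-\lambda_U}$. The union $V$ of the selected sets lies in $\calU$, and it misses atom $i$ with probability $\prod_{U\ni i}e^{-\lambda_U}=e^{-f_i}$. Thus $\one-e^{-f}=\E\one_V$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:coloring}]
\emph{Choosing the signs.} Let $T=\{p-q:p,q\in\conv(\calU)\}$. Since $x$ and $-x$ have the same distribution, $\Rad(T)=2\Rad(\calU)\le\delta m/6$. Let $\psi(s)=\max(-\delta,\min(s,\delta))$. By Claim~\ref{clm:lipschitz}, we can fix $x\in\{\pm1\}^m$ such that
\begin{equation}\label{eq:signs}
\sum_{i=1}^m x_i\psi(t_i)\le\frac{\delta m}{6}\qquad\text{for all }t\in T.
\end{equation}

\emph{The linear program.} Let $y$ maximize $\langle x,y\rangle$ subject to $y\in[-1,1]^m$ and $|y(U)|\le\delta|U|$ for all $U\in\calU$. The feasible region is compact, contains $0$, and is symmetric under $y\mapsto-y$. So it suffices to show that $J=\{i:|y_i|=1\}$ has at least $m/10$ elements. By duality,
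\[
x=f-g+z,
\]
where $f$ is a nonnegative combination of vectors $\one_U$ with $y(U)=\delta|U|$, $g$ is a nonnegative combination of vectors $\one_U$ with $y(U)=-\delta|U|$, and $z$ is supported on $J$ with $z_iy_i\ge0$ for all $i$. Taking the inner product with $y$ gives
\begin{equation}\label{eq:mass}
\delta\sum_{i=1}^m(f_i+g_i)=\langle f-g,y\rangle\le\langle x,y\rangle\le m.
\end{equation}

\emph{Rounding the dual.} By Claim~\ref{clm:round} applied to $\delta f$ and $\delta g$, the vector $t=e^{-\delta g}-e^{-\delta f}$ lies in $T$. If $i\notin J$, then $f_i-g_i=x_i$. The mean value theorem then gives $t_i=\delta x_ie^{-\delta\xi}$ for some $\xi$ between $f_i$ and $g_i$, so $0\le\xi\le f_i+g_i$. In particular $\psi(t_i)=t_i$, and
\[
x_i\psi(t_i)\ge\delta e^{-\delta(f_i+g_i)}.
\]
If $i\in J$, we simply use $x_i\psi(t_i)\ge-\delta\ge\delta e^{-\delta(f_i+g_i)}-2\delta$. Summing over $i$ and applying \eqref{eq:signs}, we get
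\[
\frac m6\ \ge\ \sum_{i=1}^m e^{-\delta(f_i+g_i)}-2|J|\ \ge\ \frac me-2|J|,
\]
where the last step is Jensen's inequality together with \eqref{eq:mass}. As $1/e-1/6>1/5$, we conclude that $|J|\ge m/10$.
\end{proof}

\subsection{Sparsifiers for Arbitrary Weights}

Let $k=\CL(\calS)\ge1$. For $n\ge k$, put
\[
\delta(n)=12\sqrt{\frac{2k\ln(en/k)}{n}}.
\]

\begin{claim}\label{clm:step}
If $w\in\R_{\ge0}^m$ has $n\ge k$ nonzero entries, then it has a $(1\pm\delta(n))$ sparsifier of size at most $19n/20$.
\end{claim}

\begin{proof}
Delete the atoms of weight zero, and relabel the others so that $w_1\ge\dots\ge w_n$. Set $w_{n+1}=0$. Let $\calU\subseteq2^{[n]}$ be the family of unions of prefixes. By Lemma~\ref{lem:count} and Claim~\ref{clm:union}, $12\Rad(\calU)/n\le\delta(n)$. Take $y$ from Lemma~\ref{lem:coloring} with $\delta=\delta(n)$, and let $\widetilde w_i=(1+y_i)w_i$. These weights are nonnegative, and at least $n/20$ of them vanish. Since $w_i=\sum_{t=i}^n(w_t-w_{t+1})$, every $S\in\calS$ satisfies
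\[
|\widetilde w(S)-w(S)|=\Big|\sum_{t=1}^n(w_t-w_{t+1})\,y(S\cap[t])\Big|\le\delta\sum_{t=1}^n(w_t-w_{t+1})\,|S\cap[t]|=\delta\,w(S).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $N=Ck\ln(2/\eps)/\eps^2$, where $C\ge2$ is a large absolute constant. Apply Claim~\ref{clm:step} repeatedly, as long as the current weights have more than $N$ nonzero entries. Let $n_0,n_1,\dots$ be the sizes at the start of these rounds, listed from the last round to the first. Then $n_j\ge(20/19)^jN$.

For $\lambda\ge1$ we have $\ln(e\lambda N/k)\le(1+\ln\lambda)\ln(eN/k)\le2\sqrt\lambda\,\ln(eN/k)$, and so $\delta(\lambda N)\le\sqrt2\,\lambda^{-1/4}\delta(N)$. Therefore
\[
\sum_j\delta(n_j)\le\sqrt2\,\delta(N)\sum_{j\ge0}(19/20)^{j/4}=O\left(\eps\sqrt{\frac{\ln C}{C}}\right),
\]
which is at most $\eps/2$ once $C$ is large. Over all rounds, the weight of each set is thus multiplied by a factor between $\prod_j(1-\delta(n_j))\ge1-\eps/2$ and $\prod_j(1+\delta(n_j))\le e^{\eps/2}\le1+\eps$. The final weights are a $(1\pm\eps)$ sparsifier of size at most $N$.
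\end{proof}

\subsection{Removing the Last Logarithm}

A set $A$ is \emph{shattered} by $\calU$ if every subset of $A$ has the form $U\cap A$ with $U\in\calU$. The \emph{VC dimension} of $\calU$ is the largest size of a shattered set. The following classical result is used only in this subsection.

\begin{theorem}[{Dudley~\cite{Dud78}; see the proof of \cite[Theorem~8.3.23]{Ver18}}]\label{thm:VC}
There is an absolute constant $C_0$ such that every nonempty family $\calU\subseteq2^{[n]}$ of VC dimension at most $k$ satisfies $\Rad(\calU)\le C_0\sqrt{kn}$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Suppose that $A$ is shattered by the family $\calU$ of unions of prefixes. For each $a\in A$, some union of prefixes meets $A$ in exactly $\{a\}$, and hence so does a single prefix. By Claim~\ref{clm:isolate}, $\calU$ has VC dimension at most $k$. By Theorem~\ref{thm:VC}, the proof of Claim~\ref{clm:step} now works with $\delta(n)=12C_0\sqrt{k/n}$. Iterate as before, with $N=Ck/\eps^2$. The errors sum to at most $\delta(N)\sum_{j\ge0}(19/20)^{j/2}=O(\eps/\sqrt C)$, which is at most $\eps/2$ once $C$ is large.
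\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have shown that $O(\CL(\calS)/\eps^2)$ atoms suffice to sparsify any weighted set system. The proof consists of a count of unions of prefixes, one linear program, and a geometric series. Two questions remain.

\textbf{Efficient constructions.} Our linear program has constraints for every set in $\calU$, and there may be exponentially many. Can sparsifiers of linear size be found in polynomial time for succinctly described systems, such as a linear code given by a generator matrix?

\textbf{Unweighted systems.} Lemma~\ref{lem:coloring} applies to the union-closure of $\calS$ itself, so for unit weights the error of the first round depends only on the non-redundancy and on $m$. Later rounds see unequal weights, and it is there that we need chain length. It would be interesting to know whether the lemma can close the gap between the upper and lower bounds of \cite{LMW26}.

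\appendix

\section{Proofs of Claims~\ref{clm:union} and~\ref{clm:lipschitz}}\label{appendix}

These are the usual textbook arguments.

\begin{proof}[Proof of Claim~\ref{clm:union}]
For $\theta>0$, Jensen's inequality and $\cosh\theta\le e^{\theta^2/2}$ give
\[
e^{\theta\Rad(\calU)}\le\sum_{U\in\calU}\E_x e^{\theta x(U)}\le|\calU|\,e^{\theta^2m/2}.
\]
Thus $\Rad(\calU)\le(\ln|\calU|)/\theta+\theta m/2$. Take the infimum over $\theta$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:lipschitz}]
We replace $\psi(t_i)$ by $t_i$ one coordinate at a time, and check that the expectation never decreases. Fix all signs except $x_i$, and let $h(t)$ be the current sum of the other terms. Then
\begin{align*}
2\E_{x_i}\sup_{t\in T}\big[h(t)+x_i\psi(t_i)\big]
&=\sup_{s,t\in T}\big[h(s)+h(t)+\psi(s_i)-\psi(t_i)\big]\\
&\le\sup_{s,t\in T}\big[h(s)+h(t)+|s_i-t_i|\big]
=2\E_{x_i}\sup_{t\in T}\big[h(t)+x_it_i\big].
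\end{align*}
In the last step, the absolute value can be dropped because $s$ and $t$ may be exchanged.
\end{proof}

\end{document}
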